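# Quantum diffusion for stretched-exponential times and the density of states of the weakly disordered Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Anderson model on $\mathbb Z^d$, $d\ge2$, with a Gaussian potential of small strength $\lambda$. We prove that a quantum particle diffuses up to time $\exp(\lambda^{-\kappa})$, and that bulk eigenfunctions are delocalized up to length $\exp(\lambda^{-\kappa})$. The previous bounds were powers of $1/\lambda$. For $d=2,3$ we also prove, in infinite volume and at real bulk energies, that the averaged Green's function decays exponentially, and that the density of states is analytic and converges uniformly to the free one.

## 1. Results

Disertori and Lager [DL], extending [DPS], proved that the density of states of a two-dimensional random band matrix is smooth and pointwise close to its limit. Band matrices serve in that work as a substitute for the weakly disordered Anderson model. Here we treat the Anderson model itself.

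Let $d\ge2$ and
$$H=\Delta+\lambda V ,$$
where $\Delta$ is the adjacency operator of $\mathbb Z^d$ and the $V_x$ are independent standard Gaussians. We use the same notation on a discrete torus. Put $e(k)=2\sum_j\cos k_j$ and, with $dk$ the normalized measure on $[-\pi,\pi]^d$,
$$\rho_0(E)=\int\delta(e(k)-E)\,dk,\qquad \nu(E)=\int\delta(e(k)-E)(\partial_1e)^2dk,\qquad \mathsf D(E)=\frac{\nu(E)}{2\pi\rho_0(E)^2}.$$
Fix a compact set $I\subset(-2d,2d)\setminus(\{0\}\cup(2d+4\mathbb Z))$. Let
$$(\beta,\kappa)=\Big(\frac{19}{10},\frac1{15}\Big)\ \text{ if }d=2,\qquad(\beta,\kappa)=\Big(\frac1{4d},\frac1{120d}\Big)\ \text{ if }d\ge3,\qquad L_\lambda=\exp(\lambda^{-\kappa}).$$
Note that $28\kappa<\beta$. Constants $c,C$ depend only on $d$ and $I$, and $\lambda>0$ is always sufficiently small.

**Theorem 1 (diffusion).** Let $t=t(\lambda)\le L_\lambda$ satisfy $\lambda^2t\to\infty$ as $\lambda\to0$. Then for every $k\in\mathbb R^d$,
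$$\mathbb E\sum_{x\in\mathbb Z^d}e^{i\lambda k\cdot x/\sqrt t}\,|e^{-itH}(x,0)|^2\longrightarrow\int\rho_0(E)\,e^{-\mathsf D(E)|k|^2}dE .$$

**Theorem 2 (delocalization).**

1. On $\mathbb Z^d$, with probability at least $1-1/L_\lambda$, every normalized eigenfunction with eigenvalue in $I$ satisfies $\sum_{|x|\le L_\lambda}|\psi(x)|^2\le1/L_\lambda$.
2. On a torus of side $L\in[\lambda^{-3},L_\lambda]$ with $N=L^d$ sites, with probability at least $1-N^{-8}$, every normalized eigenvector with eigenvalue in $I$ satisfies $\|\psi\|_\infty^2\le C(\log N)^{28}/N$.

In particular, the localization length in two dimensions is at least $\exp(\lambda^{-1/15})$.

**Theorem 3 (density of states).** Let $d\in\{2,3\}$. The function $\mathcal G_x(z)=\mathbb E(H-z)^{-1}(x,0)$ on $\mathbb Z^d$ continues analytically from the upper half-plane to $\{\operatorname{dist}(z,I)<\lambda^{50}\}$. There it satisfies
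$$|\mathcal G_x(z)|\le C\lambda^{-1}e^{-\lambda^{30}|x|/2}.$$
The density of states $\rho_\lambda$ is real analytic near $I$, and $\sup_I|\rho_\lambda-\rho_0|\le C\lambda^{\beta/4}$.

### What was known

*Diffusion.* Erdős, Salmhofer and Yau [ESY] proved a diffusive limit on $\mathbb Z^3$ up to time about $\lambda^{-2-1/9800}$. The longest times known are due to Black, Drogin and Hernández [BDH]. They prove time-averaged diffusion up to $\lambda^{-2-\kappa_d+\epsilon}$, with $\kappa_2=2/13$, $\kappa_3=2/9$, and $\kappa_d=1/2$ in high dimension.

*Localization length.* The prediction for $d=2$ is $\exp(c\lambda^{-2})$ [AALR]. The known lower bounds are roughly $\lambda^{-2}$ [SSW, Ch] and, for most eigenfunctions, $\lambda^{-2-\kappa_d/2+\epsilon}$ [BDH]. Much more is known for band matrices [YY, DYYY]. For two-dimensional band matrices of width $W$, Lai and Yang [LY] obtain $\exp(W^{1-\epsilon})$.

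Two 2026 preprints of OpenAI claim pure point spectrum for $d=2$ and an interval of absolutely continuous spectrum for $d\ge3$. I rely on the account of them in [LY], which lists only polynomial lower bounds for $d=2$ and describes the quantitative theory of extended states as open. They are not used here.

*Density of states.* Wegner's bound [W] is $\rho_\lambda\le C/\lambda$. A bound uniform in $\lambda$ was conjectured in [S]. The best result towards it is uniform Hölder continuity of the integrated density, with any exponent below $2/3$, by Fischer and Hasler [FH]. Theorem 3 and Wegner's bound prove this conjecture on $I$ for Gaussian disorder in $d=2,3$. Analyticity of $\rho_\lambda$ and decay of $\mathcal G_x(E+i0)$ were conjectured in [MPR, DR]. That program reached $\operatorname{Im}z=\lambda^{2+\epsilon}$ in two dimensions.

*What is not proved here.* We do not reach the predicted exponent $2$ in the localization length, or the predicted scale $\lambda^2$ for the width and decay rate in Theorem 3. Only Gaussian disorder is treated.

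### Method

We add the potential by Brownian motion while moving the spectral parameter along a characteristic, as in [vSW, YY]. As in [BDH], fluctuations are measured by $\ell^4$ norms of resolvent columns. As in [LY], no hierarchy of long resolvent loops is needed.

The main idea is to regard the numbers $|G_{xy}|^2$ as conductances. Their Dirichlet form is a multiple of $\|[f,G]\|_{\rm HS}^2$, and every error in its evolution factors through the commutator $[f,G]$. Errors are therefore small relative to the form itself, and they accumulate only linearly in $\log(1/\operatorname{Im}z)$. Control of the form in turn keeps the $\ell^4$ norms small.

For Theorem 3 we add a complex shift of the potential, a device familiar at strong disorder [CFS], and a cluster expansion.

## 2. The resolvent estimate

Distances $|x|$ use the maximum norm, and momenta use the Euclidean norm. We write $\|\cdot\|$ for the $\ell^2$ operator norm and $\circ$ for the entrywise product. Conjugates, real parts and imaginary parts are entrywise. Inside a matrix product, a vector stands for the corresponding diagonal matrix. For a symmetric matrix $S$ put
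$$(\mathsf L[S]f)_x=\sum_yS_{xy}(f_x-f_y).$$

For any real potential and $0<\operatorname{Im}w\le1$, the resolvent $G=(H-w)^{-1}$ is symmetric and satisfies the Ward and Combes–Thomas relations
$$\sum_y|G_{xy}|^2=\frac{\operatorname{Im}G_{xx}}{\operatorname{Im}w},\qquad\sum_ye^{c\operatorname{Im}w\,|x-y|}|G_{xy}|^2\le4\sum_y|G_{xy}|^2.\tag{2.1}$$
For the second, let $\phi$ be $c\operatorname{Im}w$-Lipschitz with $\phi(x)=0$, and put $B=e^\phi\Delta e^{-\phi}-\Delta$. Then $\|GB\|\le\frac12$ and $e^\phi G\delta_x=(1+GB)^{-1}G\delta_x$.

In Sections 2 and 3 we work on a torus of side $L\ge\lambda^{-3}$ with $N=L^d$ sites. Let $z=E+i\eta$ with $E\in I$ and $0<\eta\le\lambda^2$. Define
$$m=\int\frac{\rho_0(u)\,du}{u-E-i0},\qquad\mu=\operatorname{Im}m=\pi\rho_0(E),\qquad\sigma_*=\frac\eta\mu,\qquad\sigma_0=\lambda^2+\sigma_*\asymp\lambda^2,$$
$$w_0=z+\lambda^2m,\qquad M=(\Delta-w_0)^{-1},\qquad\omega(p)=\sigma_0\sum_x|M_{0x}|^2(1-\cos p\cdot x).$$
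For $\sigma\in[\sigma_*,\sigma_0]$ let $\Theta_\sigma$ be the Fourier multiplier with symbol
$$\theta(p)=\frac{s(1-\omega(p))}{s+(1-s)\omega(p)},\qquad s=\frac\sigma{\sigma_0}.$$
Finally put
$$\zeta=\Big(\lambda^\beta+\frac1{N\eta}\Big)^{1/4},\qquad n=\zeta^{-1/7},\qquad\text{and assume }\ n\ge\log N.\tag{2.2}$$
Then $\lambda^2\le\zeta^4$, and $\zeta\to0$ as $\lambda\to0$.

**Theorem 4.** Assume (2.2). Let $G=(H-z)^{-1}$ and $P=\sigma_*\,G\circ\bar G$. With probability at least $1-e^{-10n}$,
$$\max_x|G_{xx}-m|\le\zeta,\qquad\max_{x,y}|G_{xy}-M_{xy}|\le\zeta^{1/2},$$
and, as quadratic forms,
$$(1-\zeta^{1/2})(1-\Theta_{\sigma_*})\le\mathsf L[P]\le(1+\zeta^{1/2})(1-\Theta_{\sigma_*}).$$

The proof uses the lattice only through the next two lemmas.

**Lemma 5.**

(a) $|M_{00}-m|\le C\lambda^2$ and $|(M^2)_{00}|\le C$.

(b) $\sigma_0\sum_x|M_{0x}|^4\le\lambda^\beta$.

(c) $\omega(p)\asymp\min(1,\lambda^{-4}|p|^2)$. If $\lambda\to0$ and $|p|/\lambda^2\to0$, then $\omega(p)=(1+o(1))\,\mathsf D(E)|p|^2/(2\mu\sigma_0^2)$, uniformly in $E\in I$.

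*Proof.* The torus kernel $M$ is the periodization of the kernel on $\mathbb Z^d$. By (2.1), periodization changes the quantities above by $O(e^{-cL^{1/3}})$. Nonzero torus momenta satisfy $|p|\ge1/L$, so it suffices to work on $\mathbb Z^d$.

(a) The density $\rho_0$ is smooth near $I$. Its Stieltjes transform therefore has a bounded derivative in the upper half-plane near $I$.

(b) Let $d=2$. The curvature of $\{e=u\}$ is a nonzero multiple of $u(1-\cos k_1\cos k_2)$, so it does not vanish for $u$ near $I$. For such $u$, stationary phase gives $|\int\delta(e-u)e^{ik\cdot x}dk|\le C(1+|x|)^{-1/2}$. After a smooth partition in $u$, the other energies contribute the Fourier coefficient of a uniformly smooth function. Hence $|M_{0x}|\le C\log(1/\lambda)(1+|x|)^{-1/2}$. Together with (2.1), this gives $\sum|M_{0x}|^4\le C\log^5(1/\lambda)$.

Let $d\ge3$. Then $|M_{0x}|\le\int_0^\infty\prod_i|J_{x_i}(2t)|\,dt$. The Bessel bound $|J_j(t)|\le C(1+|t^2-j^2|)^{-1/4}$ (see [K]) gives $\|J_j\|_{L^3}\le C(1+|j|)^{-1/6}$. By Hölder's inequality, $|M_{0x}|\le C(1+|x|)^{-1/6}$. Splitting the sum at $|x|=\lambda^{-1/d}$ and using (2.1), we get $\sigma_0\sum|M_{0x}|^4\le C\lambda+C\lambda^{1/(3d)}$.

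(c) The upper bound follows from (2.1). So does the bound $O(\lambda^{-8}|p|^4)$ on the remainder when the cosine is expanded to second order. The quadratic term is
$$\frac{\sigma_0}2\int\frac{(p\cdot\nabla e)^2}{|e-w_0|^4}\,dk=(1+o(1))\frac{\sigma_0|p|^2}2\cdot\frac{\pi\nu(E)}{2(\mu\sigma_0)^3},$$
which gives the asymptotic formula.

For the lower bound put $h(k)=e(k+p)-e(k)$. By Plancherel,
$$\omega(p)=\frac{\sigma_0}2\int\frac{h(k)^2\,dk}{|e(k+p)-w_0|^2|e(k)-w_0|^2}\ge\frac c{\lambda^2}\int_{|e(k)-E|\le\lambda^2}\min(1,\lambda^{-4}h^2)\,dk.$$
Consider the $2^d$ points with coordinates $k_j=\pm\arccos(E/2d)$. At these points $e=E$ and $|\nabla e|\ge c$. Changing the sign of $k_j$ changes $h$ by $\pm4\sin k_j\sin p_j$. The mean of $h$ over these points is $-\frac Ed\sum_j(1-\cos p_j)$. Since $0\notin I$, it follows that $|h|\ge c|p|$ at one of them. The function $h/|p|$ is uniformly Lipschitz, so this bound persists on a part of the integration domain of measure $c\lambda^2$. ∎

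Since $0\le\omega\le3$, we have $s+(1-s)\omega\asymp s+\omega$. With $\ell=\lambda^{-1}\sigma^{-1/2}$, Lemma 5(c) gives
$$|\theta(p)|\le\frac C{1+\ell^2|p|^2}+Cs|1-\omega(p)|,\qquad0\le1-\theta(p)\le C\min(1,\ell^2|p|^2).\tag{2.3}$$
Let $\mathcal R^0_\sigma$ be the inverse of $\sigma(1-\Theta_\sigma)$ on $\mathbf 1^\perp$. Its symbol is
$$\frac1{\sigma_0\omega(p)}+\frac1\sigma-\frac1{\sigma_0}\ \asymp\ \frac1\sigma+\frac{\lambda^2}{|p|^2}.\tag{2.4}$$

**Lemma 6.** We have $\|\Theta_\sigma\|_{2\to\infty}\le C\zeta^2\sigma^{1/2}$. For $\phi\perp\mathbf 1$,
$$\langle\phi,\mathcal R^0_\sigma\phi\rangle\le C\sigma^{-1}\|\phi\|_2^2+C\lambda^2n\|\phi\|_1^2.$$

*Proof.* By Lemma 5(a), $1-\omega$ is the symbol of $\sigma_0M\circ\bar M$ up to an additive $O(\lambda^2)$. Thus (2.3) and Lemma 5(b) give
$$\frac1N\sum_p\theta(p)^2\le C\big(N^{-1}+\ell^{-2}+s^2\sigma_0\lambda^\beta+s^2\lambda^4\big)\le C\sigma\zeta^4.$$
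The second claim follows from (2.4) and $N^{-1}\sum_{p\ne0}|p|^{-2}\le C\log L$. Both momentum sums use $d\ge2$. ∎

## 3. Proof of Theorem 4

### The flow

Let $B_a$ be independent Brownian motions indexed by the sites. For $0\le\tau\le\tau_*=\log(\sigma_0/\sigma_*)$ set
$$\sigma=\sigma_0e^{-\tau},\qquad H_\tau=\Delta+\operatorname{diag}\int_0^\tau\sqrt\sigma\,dB,\qquad w=z+(\sigma-\sigma_*)m,\qquad G=(H_\tau-w)^{-1}.$$
Then $\operatorname{Im}w=\mu\sigma$ and $\tau_*\le\log N\le n$. At time $0$ we have $G=M$. At time $\tau_*$, $G$ has the law of $(H-z)^{-1}$.

Write
$$g_x=G\delta_x,\qquad\Lambda_x=G_{xx}-m,\qquad P=\sigma\,G\circ\bar G,\qquad Q=\sigma\,G\circ G,\qquad\mathcal L=\mathsf L[P].$$
Itô's formula gives
$$dG=\sigma\,G\Lambda G\,d\tau-\sqrt\sigma\sum_ag_ag_a^T\,dB_a,\tag{3.1}$$
$$dP=\big(P^2-P+2\sigma^2\operatorname{Re}(\bar G\circ G\Lambda G)\big)d\tau-2\sigma^{3/2}\sum_a\operatorname{Re}(\bar G\circ g_ag_a^T)\,dB_a,\tag{3.2}$$
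$$dQ=\big(Q^2-Q+2\sigma^2\,G\circ G\Lambda G\big)d\tau-2\sigma^{3/2}\sum_a(G\circ g_ag_a^T)\,dB_a.\tag{3.3}$$

We use a standard martingale bound. If $A_a$ are adapted real symmetric matrices of size at most $N$ with $\|\sum_aA_a^2\|\le v^2$, then
$$\mathbb P\Big(\sup_{\tau\le n}\Big\|\sum_a\int_0^\tau A_a\,dB_a\Big\|>10nv\Big)\le2Ne^{-50n}.\tag{3.4}$$
Indeed, $\partial_u^2\operatorname{tr}e^{X+uA}|_{u=0}\le\operatorname{tr}(e^XA^2)$. So if $X_\tau$ is the martingale, $e^{-\gamma^2v^2\tau/2}\operatorname{tr}e^{\gamma X_\tau}$ is a supermartingale, and we take $\gamma=\pm10/v$. We call $v$ the *rate*. Complex scalar martingales are split into real and imaginary parts.

We apply (3.4) to $O(N^2+n)$ stopped martingales. All the resulting bounds hold together with probability at least $1-e^{-10n}$.

### The stopping time

Let $\vartheta$ be the infimum of the times at which one of the following fails, with $\vartheta=\infty$ if all hold on $[0,\tau_*]$:

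- **(S1)** $\max_x\sigma\|g_x\|_4^4\le\zeta^3$.
- **(S2)** $(1-\zeta^{1/2})(1-\Theta_\sigma)\le\mathcal L\le(1+\zeta^{1/2})(1-\Theta_\sigma)$.
- **(S3)** $\|\Lambda\|_\infty\le\zeta$ and $\|Q\mathbf 1\|_\infty\le\frac14$.

At time $0$ we have $\mathcal L=1-\Theta_{\sigma_0}$. By Lemma 5, the quantity in (S1) is then at most $\zeta^4$, and those in (S3) are $O(\lambda^2)$.

We show that each condition holds with room to spare up to $\vartheta\wedge\tau_*$. Continuity then gives $\vartheta=\infty$. All processes below are stopped at $\vartheta\wedge\tau_*$.

By (2.1) and (S3), the row sums $r=P\mathbf 1$ satisfy $r_x=1+O(\zeta)$. Using also $\|f\|_4^2\le\|f\|_2\|f\|_\infty$, we obtain
$$\|G\|\le C\sigma^{-1},\quad\|g_x\|_2\le C\sigma^{-1/2},\quad\|G\|_{2\to4}\le C\sigma^{-3/4},\quad\|g_x\|_4\le\zeta^{3/4}\sigma^{-1/4}.\tag{3.5}$$
Since $P=\operatorname{diag}(r)-\mathcal L$, condition (S2) gives
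$$\|P-\Theta_\sigma\|\le C\zeta^{1/2}.\tag{3.6}$$

### Step 1: the $\ell^4$ norms

Fix $x$ and let $q=\sqrt\sigma\,g_x\circ g_x$. Then $\|q\|_2^2=\sigma\|g_x\|_4^4\le\zeta^3$ and $\|q\|_1\le C\sigma^{-1/2}$. By (3.6) and Lemma 6,
$$W:=\langle|q|,P|q|\rangle\le C\zeta^{1/2}\|q\|_2^2+C\zeta^2\sigma^{1/2}\|q\|_1\|q\|_2\le C\zeta^{7/2}.$$
From (3.1),
$$dq=\big(-\tfrac12q+Qq+2\sigma^{3/2}g_x\circ G\Lambda g_x\big)d\tau-2\sigma\sum_aG_{xa}\,(g_x\circ g_a)\,dB_a.$$
We have $|\langle q,Qq\rangle|\le W$. By (3.5), the last drift term has $\ell^2$ norm at most $2\sigma^{3/2}\|g_x\|_4\|G\Lambda g_x\|_4\le C\zeta^{7/4}$. The squared $\ell^2$ norms of the martingale coefficients sum to $4W$.

Hence the drift of $\|q\|_2^2$ is at most $6W+C\zeta^{7/4}\|q\|_2\le C\zeta^{13/4}$. Its martingale part has rate at most $4\|q\|_2\sqrt W\le C\zeta^{13/4}$. Therefore
$$\|q\|_2^2\le\zeta^4+Cn\zeta^{13/4}=o(\zeta^3),$$
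which improves (S1).

### Step 2: the Dirichlet form

Let $\mathcal E=\sigma\mathcal L$. For real $f$ put $Y=[f,G]$, so that $Y_{xy}=(f_x-f_y)G_{xy}$ and
$$\langle f,\mathcal Ef\rangle=\tfrac12\sigma^2\|Y\|_{\rm HS}^2.$$

We apply $\mathsf L$ to each term of (3.2). Writing $f_x-f_y=(f_x-f_a)-(f_y-f_a)$ gives
$$\langle f,\mathsf L[P^2]f\rangle=\sum_{a,x}r_aP_{ax}(f_x-f_a)^2-\|\mathcal Lf\|_2^2=(2+O(\zeta))\langle f,\mathcal Lf\rangle-\|\mathcal Lf\|_2^2.$$
Since $f$ commutes with $\Lambda$, we have $[f,G\Lambda G]=Y\Lambda G+G\Lambda Y$. So the term containing $\Lambda$ contributes
$$\sigma^2\operatorname{Re}\langle Y,\,Y\Lambda G+G\Lambda Y\rangle_{\rm HS}=O(\zeta)\langle f,\mathcal Lf\rangle.$$
Write $O(\zeta\mathcal E)$ for a symmetric matrix lying between $\pm C\zeta\mathcal E$. Since $d\sigma=-\sigma\,d\tau$, the linear terms cancel and
$$d\mathcal E=\big(-\sigma^{-1}\mathcal E^2+O(\zeta\mathcal E)\big)d\tau+\sum_aA_a\,dB_a,\qquad(A_af)_x=-2\sigma^{5/2}\operatorname{Re}\big[G_{xa}(\bar YG)_{xa}\big].\tag{3.7}$$
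Each $A_a$ is symmetric and annihilates $\mathbf 1$.

We estimate $A_af$ in two ways, using (3.5). Hölder's inequality in $a$ gives
$$\sum_a\|A_af\|_2^2\le4\sigma^5\sum_x\|g_x\|_4^2\,\|G\|_{2\to4}^2\,\|Y_{x\cdot}\|_2^2\le C\zeta^{3/2}\sigma\langle f,\mathcal Ef\rangle.$$
Cauchy–Schwarz in $x$ gives
$$\sum_a\|A_af\|_1^2\le4\sigma^5\max_a\|g_a\|_2^2\,\|\bar YG\|_{\rm HS}^2\le C\langle f,\mathcal Ef\rangle.$$
Let $\mathcal R=\mathcal E^{-1}$ on $\mathbf 1^\perp$. By (S2), $\mathcal R\le2\mathcal R^0_\sigma$. Lemma 6 and the last two bounds give the key inequality
$$\sum_aA_a\mathcal RA_a\le C(\zeta^{3/2}+\lambda^2n)\,\mathcal E\le C\zeta^{3/2}\mathcal E.\tag{3.8}$$

The Itô correction for $\mathcal R$ is $\sum_a\mathcal RA_a\mathcal RA_a\mathcal R\,d\tau$, which (3.8) controls. Also $d\mathcal R^0_\sigma=\sigma^{-1}d\tau$ by (2.4). Thus (3.7) becomes
$$d(\mathcal R-\mathcal R^0_\sigma)=O(\zeta\mathcal R)\,d\tau-\sum_a\mathcal RA_a\mathcal R\,dB_a.$$

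Fix a time $u$ that is either $\tau_*$ or an integer below $\tau_*$, and let $S=(\mathcal R^0_{\sigma(u)})^{-1/2}$. The matrix $\mathcal R^0_\sigma$ increases with $\tau$. So for $\tau\le u$ we have $S\mathcal RS\le2$ and $\mathcal RS^2\mathcal R\le2\mathcal R$. By (3.8),
$$\sum_a(S\mathcal RA_a\mathcal RS)^2\le2S\mathcal R\Big(\sum_aA_a\mathcal RA_a\Big)\mathcal RS\le C\zeta^{3/2}.$$
By (3.4), $\|S(\mathcal R-\mathcal R^0_\sigma)S\|\le Cn\zeta^{3/4}=o(\zeta^{1/2})$ for $\tau\le u$. For $u-1\le\tau\le u$, (2.4) gives $\mathcal R^0_{\sigma(u)}\le C\mathcal R^0_\sigma$. Hence $\mathcal R$ lies between $(1\pm o(\zeta^{1/2}))\mathcal R^0_\sigma$. Taking inverses improves (S2).

### Step 3: the diagonal entries

We first show that $U=(1-Q)^{-1}$ exists and satisfies
$$\|U\|\le3,\qquad\|U\|_{\infty\to\infty}\le Cn.\tag{3.9}$$
The Hermitian part of $Q$ is
$$\operatorname{Re}Q=\sigma\operatorname{Re}G\circ\operatorname{Re}G-\sigma\operatorname{Im}G\circ\operatorname{Im}G.$$
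The subtracted matrix is positive semidefinite by the Schur product theorem. The first matrix has nonnegative entries and equals $\frac12(P+\operatorname{Re}Q)$. By (S3), its row sums are at most $2/3$. Hence $\|e^{-t(1-Q)}\|\le e^{-t/3}$.

Since $|Q_{xy}|=P_{xy}$, we also have
$$\|e^{-t(1-Q)}\|_{\infty\to\infty}\le\min\big(e^{C\zeta t},\sqrt Ne^{-t/3}\big).$$
Integrating in $t$ proves (3.9). This passage from $\ell^2$ to $\ell^\infty$ at logarithmic cost follows [EKYY].

We treat two cases together: $(v,\alpha)=(\Lambda,1)$ and $(v,\alpha)=(\mathbf 1,0)$. In both,
$$dv=\alpha\Big(Qv\,d\tau-\sqrt\sigma\sum_ag_a\circ g_a\,dB_a\Big).$$
Let $Z=Uv$. Then $(1-Q)\,dZ=dv+dQ\,Z+dQ\,dZ$ and $(Q^2-Q)Z=-Qv$. So (3.3) gives
$$dZ=(\alpha-1)UQv\,d\tau+Ub\,d\tau+U\Xi\,dB,\tag{3.10}$$
where
$$\Xi=-\sqrt\sigma\,G\circ(\alpha G+2\sigma GZG),\qquad F=\sqrt\sigma\,G\circ(U\Xi),$$
$$b_x=2\sigma^2(GZG\Lambda G)_{xx}-2\sigma(GFG)_{xx}.$$

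The matrix $\Xi$ is symmetric. By (3.5), its rows have $\ell^2$ norm at most $C\zeta^{3/4}(\alpha\zeta^{3/4}+\|Z\|_\infty)$. Since $\|Z\|_\infty\le Cn\|v\|_\infty$, this is at most
$$\xi=C\zeta^{3/2}\ \text{ if }\alpha=1,\qquad\xi=Cn\zeta^{3/4}\ \text{ if }\alpha=0.$$
By (3.9), the rows of $U\Xi$ have $\ell^2$ norm at most $Cn\xi$, and its columns at most $3\xi$. By Cauchy–Schwarz, all rows and columns of $F$ have $\ell^1$ norm at most $Cn\xi$. Hence $\|F\|\le Cn\xi$, and
$$\|b\|_\infty\le C\zeta\|Z\|_\infty+C\|F\|\le Cn\xi.$$
By (3.4) and (3.9), the time integral of the last two terms of (3.10) is at most $Cn^3\xi$ in $\ell^\infty$.

For $\alpha=1$ this gives
$$\|\Lambda\|_\infty\le3\|Z\|_\infty\le Cn\lambda^2+Cn^3\zeta^{3/2}=o(\zeta).$$
For $\alpha=0$ put $y=Z-\mathbf 1=UQ\mathbf 1$. Equation (3.10) reads $dy=-y\,d\tau+dX$, with $X_0=0$ and $\|X\|_\infty\le Cn^3\xi$. Therefore $\|y\|_\infty\le\|y_0\|_\infty+2\sup\|X\|_\infty$, and
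$$\|Q\mathbf 1\|_\infty\le3\|y\|_\infty\le Cn\lambda^2+Cn^4\zeta^{3/4}=o(1).$$
This improves (S3), so $\vartheta=\infty$.

Finally, by (3.1) and (3.5), each $G_{xy}$ has drift $O(\zeta)$ and rate at most $\zeta^{3/2}$. Thus $|G_{xy}-M_{xy}|\le Cn\zeta\le\zeta^{1/2}$. This proves Theorem 4. ∎

## 4. Delocalization and diffusion

If $\log N\le C\lambda^{-\kappa}$, then $\lambda^\beta(\log N)^{28}\to0$. In that case (2.2) holds as soon as $N\eta\ge2(\log N)^{28}$.

**Proof of Theorem 2.** A normalized eigenfunction with eigenvalue within $\eta$ of $E$ satisfies
$$|\psi(x)|^2\le2\eta\operatorname{Im}G_{xx}(E+i\eta).$$
For part 2, take $\eta=2(\log N)^{28}/N$ and apply Theorem 4 on an $\eta$-net of $I$. The net has at most $N$ points, and $e^{-10n}\le N^{-10}$.

For part 1, take $\eta=L_\lambda^{-d-2}$ and $L=\lceil\eta^{-3}\rceil$. Let $G^L$ be the periodic resolvent in the centered box of side $L$. Let $\chi$ be a $C/L$-Lipschitz cutoff that equals $1$ on $|x|\le L/8$ and vanishes on $|x|\ge L/4$. The resolvent identity gives
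$$\|G\chi-\chi G^L\|\le C/(L\eta^2)\le1.$$
Applying Theorem 4 on an $\eta$-net, we get $|\psi(x)|^2\le C\eta$ for all $|x|\le L_\lambda$. Sum over $x$. ∎

**Proof of Theorem 1.** Let $H^L$ be the periodic operator in the centered box of side $L=\lceil t^2\rceil$, and let $\chi(x)=(1-t^{-3/2}|x|)_+$. Duhamel's formula gives
$$\|e^{-itH}\delta_0-\chi e^{-itH^L}\delta_0\|_2\le Ct^{-1/2}.$$
So the two position distributions agree up to $o(1)$ in total variation, and both concentrate on $|x|\le t^{3/2}=o(L)$. We may therefore work on the torus and replace $\lambda k/\sqrt t$ by the nearest torus momentum $p$.

By translation invariance, we must find the limit of $\phi(1)$, where
$$\phi(a)=\frac1N\mathbb E\sum_{x,y}e^{ip\cdot(x-y)}|e^{-iatH}(x,y)|^2=\frac1N\mathbb E\sum_{i,j}|\langle\psi_i,e^{ip\cdot x}\psi_j\rangle|^2e^{iat(E_i-E_j)}.$$
Here $(E_i,\psi_i)$ are the eigenpairs, with $\psi_i$ real. The second expression shows that $\phi$ is the characteristic function of a symmetric probability measure $\pi_\lambda$.

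Fix $u>0$ and set $\eta=u/(2t)$. By Plancherel,
$$\int\frac{u^2\,\pi_\lambda(d\xi)}{u^2+\xi^2}=u\int_0^\infty e^{-ua}\phi(a)\,da=\int_{\mathbb R}F_p(E)\,dE,$$
where
$$F_p(E)=\frac\eta{\pi N}\mathbb E\sum_{x,y}e^{ip\cdot(x-y)}|G_{xy}(E+i\eta)|^2.$$
Theorem 4 and (3.6) give $F_p=\rho_0\,\theta(p)+o(1)$ and $F_0=\rho_0+o(1)$, uniformly on $I$. The exceptional event contributes at most $C\eta^{-1}N^{-10}$.

We have $s=\eta/(\mu\sigma_0)\to0$ and $|p|/\lambda^2\to0$. By Lemma 5(c), $\omega(p)/s\to\mathsf D(E)|k|^2/u$. Hence $\theta(p)\to u/(u+\mathsf D(E)|k|^2)$.

Moreover $|F_p|\le F_0$ and $\int F_0=1$. So energies outside $I$ contribute at most $1-\int_I\rho_0+o(1)$. Letting $I$ exhaust the admissible energies, we obtain
$$\int\frac{u^2\,\pi_\lambda(d\xi)}{u^2+\xi^2}\longrightarrow\int\frac{u\,\rho_0(E)\,dE}{u+\mathsf D(E)|k|^2}\qquad\text{for all }u>0.$$
Thus, on the imaginary axis, the Stieltjes transform of $\pi_\lambda$ converges to that of a probability measure, namely the $\rho_0$-mixture of Cauchy laws of width $\mathsf D(E)|k|^2$. So $\pi_\lambda$ converges weakly to this mixture. Evaluating the characteristic functions at $a=1$ proves the theorem. ∎

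## 5. Decay beyond the diffusive length

From now on $d\in\{2,3\}$, and
$$\eta=\lambda^{50},\qquad R=\lceil\lambda^{-30}\rceil,\qquad z=E+i\eta\ \text{ with }E\in I.$$
The length $R$ exceeds the diffusive length $\lambda^{-1}\eta^{-1/2}=\lambda^{-26}$. It is still small enough that $\eta^2R^d/\lambda^2\le C\lambda^8$, which will make a complex shift of size $\eta$ on a box of side $R$ harmless. These two requirements are compatible only for $d<4$.

**Proposition 7.** Fix $A>0$. On the torus of side $5R$, for small $\lambda$, with probability at least $1-\lambda^A$,
$$\sum_{|x-y|>R/2}|G_{xy}(z)|^2\le\lambda^A.$$

*Proof.* We use the flow of Section 3. Here $\zeta\asymp\lambda^{\beta/4}$, condition (2.2) holds, and $\tau_*\le50\log(1/\lambda)$. Put $\varrho=\lambda^{-29}$ and $\varepsilon=\zeta^{1/20}$.

*Step 1: every row of $P$ is concentrated.* We claim that with probability at least $1-2e^{-10n}$, we have $\vartheta=\infty$ and
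$$\max_x\sum_{|y-x|>\varrho}P_{xy}\le\varepsilon\qquad\text{for all }\tau\le\tau_*.\tag{5.1}$$
Fix $x_0$, and let $f(y)=\min(1,|y-x_0|/\varrho)$ and $b=(P-1)f$. Since $f(x_0)=0$, it suffices to prove $\|b\|_\infty\le\varepsilon$.

By (3.2), $db=Pb\,d\tau+dX$, where $X$ starts at zero and
$$dX_x=2\sigma^2\operatorname{Re}(\bar GfG\Lambda G)_{xx}\,d\tau-2\sigma^{3/2}\sum_a\operatorname{Re}\big[G_{xa}(\bar GfG)_{xa}\big]dB_a.$$
By (3.5), the drift is $O(\zeta)$ and the rate is $O(\zeta^{3/4})$. So (3.4) gives $\|X\|_\infty\le\zeta^{1/2}$ for all $x_0$ and $\tau$.

While $\sigma\ge\lambda^4$, (2.1) gives $\|b\|_\infty\le C\zeta+C/(\sigma\varrho)\le C\zeta$.

Now let $\sigma\le\lambda^4$, so that $s\le\lambda^2$ and $\lambda^{-3}\le\ell\le C\lambda^{-26}$. Let $\Pi$ be the operator that averages over cubes of radius $\varepsilon\ell$. The symbol of $1-\Pi$ is $O(\min(1,\varepsilon^2\ell^2|p|^2))$. By (2.3) and (3.6), $\|P(1-\Pi)\|\le C\varepsilon^2$. Interpolating with the bound $\|P(1-\Pi)\|_{\infty\to\infty}\le C$ gives
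$$\|P(1-\Pi)\|_{q\to q}\le C\varepsilon^{4/q}\qquad(q\ge2).\tag{5.2}$$

Next we bound $\Pi b$. Fix a site $a$ and let $\pi_a=\Pi\delta_a$. Let $0\le\chi\le1$ be a rescaled smooth bump, equal to $1$ within distance $\ell/\varepsilon$ of $a$ and to $0$ beyond distance $2\ell/\varepsilon$. For $x\in\operatorname{supp}\pi_a$ and all $y$,
$$|f_y-f_x|\le\frac{3\ell}{\varepsilon\varrho}+\chi_x-\chi_y.$$
By (S2),
$$|(\Pi b)_a|\le C\zeta+\frac{C\ell}{\varepsilon\varrho}+\langle\pi_a,\mathcal L\chi\rangle\le C\varepsilon^2+\|(1-\Theta_\sigma)\chi\|_\infty+C\zeta^{1/2}\|\pi_a\|_2\|\chi\|_2.$$
By (2.3), the middle term is at most $CN^{-1}\sum_p\ell^2|p|^2|\hat\chi(p)|\le C\varepsilon^2$. The last term is at most $C\varepsilon^{10-d}$. So $\|P\Pi b\|_\infty\le C\varepsilon^2$.

Combining this with (5.2),
$$\|b_\tau\|_q\le CN^{1/q}(\zeta^{1/2}+\tau_*\varepsilon^2)+C\varepsilon^{4/q}\int_0^\tau\|b_{\tau'}\|_q\,d\tau'.$$
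Both $N$ and $1/\varepsilon$ are comparable to fixed powers of $1/\lambda$. So we can fix $q$, independent of $\lambda$, with $N^{1/q}\le\varepsilon^{-1/2}$. Since $\tau_*\varepsilon^{4/q}\to0$, Gronwall's lemma gives $\|b\|_\infty\le\|b\|_q\le\varepsilon$. This proves (5.1).

*Step 2: tails.* Let $\vartheta'$ be the minimum of $\vartheta$ and the first time the left side of (5.1) reaches $2\varepsilon$. Put
$$h(u)=\frac1N\sum_{|x-y|>u}P_{xy}.$$
We bound the drift of $h(u)$ before time $\vartheta'$, for $u\ge2\varrho$.

Suppose $|x-y|>u$, and let $a$ be any site. Either one of $|x-a|$, $|y-a|$ exceeds $u-\varrho$, or both exceed $\varrho$ and one exceeds $u/2$. So the term $P^2$ in (3.2) contributes at most $3h(u-\varrho)+4\varepsilon h(u/2)$.

For the term containing $\Lambda$, write $G=G'+G''$ with
$$G'_{xy}=G_{xy}\,\frac{|B(x,u/6)\cap B(y,u/3)|}{|B(0,u/6)|},$$
where $B(x,r)$ is the ball of radius $r$. The multiplier has the form $\langle\alpha_x,\beta_y\rangle$ with uniformly bounded vectors, so $\|G'\|\le C\|G\|$. It lies in $[0,1]$, equals $1$ for $|x-y|\le u/6$, and vanishes for $|x-y|>u/2$. Hence, at distances greater than $u$,
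$$G\Lambda G=G''\Lambda G+G'\Lambda G''.$$
The right side has Hilbert–Schmidt norm at most $C\zeta\sigma^{-1}\|G''\|_{\rm HS}$. This term therefore contributes at most $C\zeta h(u/6)$.

In total, the drift of $h(u)$ is at most $3h(u-\varrho)+C\varepsilon h(u/6)$.

Fix an integer $j\ge2$ and let
$$\Psi_\tau=\sup_{u>0}u^j\,\mathbb E[h_\tau(u);\ \tau<\vartheta'].$$
For $u\le j\varrho$ use $h\le2$. For $u\ge j\varrho$, bound the expectation by $\mathbb Eh_{\tau\wedge\vartheta'}(u)$, integrate the drift, and use $(u/(u-\varrho))^j\le4$. At time $0$, (2.1) gives $u^jh(u)\le C_j\lambda^{-2j}$. For small $\lambda$ we obtain
$$\Psi_\tau\le C_j\varrho^j+13\int_0^\tau\Psi_{\tau'}\,d\tau'.$$
Hence $\mathbb E[h_{\tau_*}(R/2);\ \vartheta'=\infty]\le C_j\lambda^{j-650}$.

Now $j$ is arbitrary, $N/\sigma_*$ is bounded by a fixed power of $1/\lambda$, and $e^{-10n}$ is smaller than every power of $\lambda$. Markov's inequality finishes the proof. ∎

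## 6. Proof of Theorem 3

We work on a torus whose side is an arbitrarily large multiple of $R$, divided into blocks of side $R$. All bounds will be uniform in its size.

For a set $S$ of blocks, $S^k$ denotes the set of blocks within block distance $k$ of $S$, and $1_S$ is the indicator of the union of the blocks in $S$. Two blocks are adjacent if their block distance is $1$.

### Regular blocks

For a block $j$, let $G^j$ be the resolvent at $z$ on $\{j\}^2$ with periodic boundary conditions. Put $A_j=1_{\{j\}^1}G^j1_j$. Then
$$(H-z)A_j=1_j+K_j,\qquad K_j=[\Delta,1_{\{j\}^1}]\,G^j1_j.\tag{6.1}$$
Call $j$ *regular* if $\|K_j\|\le\lambda^{100}$. This event depends only on the potential in $\{j\}^2$. By Proposition 7, its probability is at least $1-\lambda^{200}$.

Transposing (6.1) shows that, for a regular block $j$,
$$(H-z)\psi=0\text{ on }\{j\}^1\quad\Longrightarrow\quad\|1_j\psi\|_2\le\lambda^{100}\|1_{\{j\}^2}\psi\|_2.\tag{6.2}$$
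Equation (6.1) also gives $G1_j=A_j-GK_j$. Apply this to the block containing $0$. Using Theorem 4 for $G^j$, the bound $|M_{x0}|\le C/\lambda$, and $\|G\|\le\lambda^{-50}$, we get
$$\|G_{00}-m\|_{L^2(\mathbb P)}\le C\lambda^{\beta/4},\qquad\|G_{x0}\|_{L^2(\mathbb P)}\le C\lambda^{-1}.\tag{6.3}$$

### Mixed differences

Let $V'$ be an independent copy of $V$. For a set $Y$ of blocks, let $V^Y$ equal $V'$ on $Y$ and $V$ elsewhere. For a set $X$ of blocks define
$$\partial_XG=\sum_{Y\subset X}(-1)^{|Y|}G(z;V^Y).$$
Fix $x$. Let $T(X)$ be the least size of a connected set of blocks that contains $X$ and the blocks of $0$ and $x$.

**Lemma 8.** $\|\partial_XG_{x0}\|_{L^2(\mathbb P)}\le2^{|X|}\min\big(C\lambda^{-1},\ \lambda^{cT(X)-52}\big)$.

*Proof.* The first bound follows from (6.3). We prove the second.

Call a block *bad* if it fails to be regular for some $V^Y$. This depends only on $(V,V')$ in its $2$-neighborhood and has probability at most $C\lambda^{200}$. Let $\mathcal B$ be the set of bad blocks.

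Partition the blocks into *cells*: the connected components of $\mathcal B^3$, and the single blocks outside $\mathcal B^3$. For every cell $\Gamma$, the set $\Gamma^3\setminus\Gamma$ contains no bad block. The partition is the same for all the potentials $V^Y$.

For any one of these potentials, let $G^\Gamma$ be the resolvent of the restriction of $H$ to $\Gamma^4$. Set
$$A_\Gamma=1_{\Gamma^2}G^\Gamma1_\Gamma,\qquad K_\Gamma=[\Delta,1_{\Gamma^2}]\,G^\Gamma1_\Gamma,$$
so that $(H-z)A_\Gamma=1_\Gamma+K_\Gamma$.

The commutator involves only blocks $j\in\Gamma^3\setminus\Gamma^1$. These are regular and satisfy $\{j\}^1\subset\Gamma^4\setminus\Gamma$. Apply (6.2) to $\psi=G^\Gamma1_\Gamma\phi$ and sum the squares over $j$. This gives $\|K_\Gamma\|\le C\lambda^{100}/\eta$.

The sets $\Gamma^4$ have bounded overlap. So $A=\sum_\Gamma A_\Gamma$ and $K=\sum_\Gamma K_\Gamma$ satisfy $\|A\|\le C/\eta$ and $\|K\|\le\lambda$, and
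$$G=\sum_{k\ge0}(-1)^kAK^k.$$

Expand $(AK^k)_{x0}$ over sequences of cells $\Gamma_0,\dots,\Gamma_k$. A nonzero term depends only on the potential in $S=\bigcup_i\Gamma_i^4$. This set is connected and contains the blocks of $0$ and $x$. The operation $\partial_X$ annihilates the term unless $X\subset S$. A surviving term therefore has
$$T(X)\le|S|\le9^d(k+1)+15^d|S\cap\mathcal B|.\tag{6.4}$$

Let $\mathcal A$ be the event that some connected set $S$, containing the block of $0$ and of size at least $T(X)$, has $15^d|S\cap\mathcal B|\ge|S|/2$. There are at most $C^i$ connected sets of size $i$ containing a given block. Among any collection of blocks, a fixed fraction have disjoint $2$-neighborhoods, and these are bad independently. Hence
$$\mathbb P(\mathcal A)\le\sum_{i\ge T(X)}(2C)^i\lambda^{c'i}\le\lambda^{c'T(X)/2}.$$

Outside $\mathcal A$, (6.4) shows that $\partial_X(AK^k)_{x0}=0$ whenever $k+1<T(X)/(2\cdot9^d)$. Summing the remaining terms in norm gives
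$$|\partial_XG_{x0}|\le C2^{|X|}\eta^{-1}\lambda^{cT(X)-1}.$$
On $\mathcal A$ use $|\partial_XG_{x0}|\le2^{|X|}/\eta$. ∎

### The complex shift

For real $u$ we have $G(z+u;V)=G(z;V-u/\lambda)$. Shifting the Gaussian measure gives
$$\mathbb E\,G_{x0}(z+u)=\mathbb E\Big[G_{x0}(z)\prod_j\Omega_j\Big],\qquad\Omega_j=\prod_{y\in j}\exp\Big(-\frac{uV_y}\lambda-\frac{u^2}{2\lambda^2}\Big).$$
On a finite torus the right side is entire in $u$. It therefore defines the analytic continuation $\mathcal G_x(z+u)$ of the finite-volume average.

The $\Omega_j$ are independent and have mean $1$. For complex $|u|\le2\eta$,
$$\mathbb E|\Omega_j-1|^2=\exp(|u|^2R^d/\lambda^2)-1\le C\lambda^8.$$
Expanding $\prod_j(1+(\Omega_j-1))$ gives
$$\mathcal G_x(z+u)=\sum_X\mathbb E\Big[\partial_XG_{x0}\prod_{j\in X}(\Omega_j-1)\Big].$$
We could replace $G$ by $\partial_XG$ here because every term with $Y\ne\emptyset$ contains an independent factor of mean zero.

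At most $C^T$ sets $X$ have $T(X)=T$, and always $T(X)\ge|x|/R$. For small $\lambda$,
$$\sum_{T\ge|x|/R}C^T\min\big(C\lambda^{-1},\lambda^{cT-52}\big)\le C\lambda^{-1}e^{-|x|/R}.$$
To see this, use the first bound for $T\le104/c$ and the second for larger $T$.

By Cauchy–Schwarz and Lemma 8, each block of $X$ carries a further factor $C\lambda^4$. Therefore, for $|u|\le2\eta$,
$$|\mathcal G_x(z+u)|\le C\lambda^{-1}e^{-|x|/R},\qquad|\mathcal G_x(z+u)-\mathcal G_x(z)|\le C\lambda^3.\tag{6.5}$$

The discs $|z'-(E+i\eta)|\le2\eta$, $E\in I$, cover $\{\operatorname{dist}(z',I)<\eta\}$. As the torus grows, the finite-volume averages converge in the upper half-plane to the average on $\mathbb Z^d$. By (6.5) and Vitali's theorem, they converge on this neighborhood of $I$ as well. The limit is analytic and obeys the same bounds.

Since $\mathcal G_0$ is the Stieltjes transform of the density of states measure, $\rho_\lambda=\pi^{-1}\operatorname{Im}\mathcal G_0$ is real analytic near $I$. Finally, (6.3) and (6.5) with $u=-i\eta$ give $|\mathcal G_0(E)-m|\le C\lambda^{\beta/4}$. Taking imaginary parts proves Theorem 3. ∎
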